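\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\de}{\,\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\DN}{DN}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Generic Dirichlet-to-Neumann spectral determination]{Generic determination of the shape and the refraction index from the Dirichlet-to-Neumann spectrum}
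\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of the Dirichlet-to-Neumann map at a single frequency determine a generic smooth domain in $\R^3$ with connected boundary up to congruence, among all smooth domains whose boundary has simple length spectrum. They also determine the frequency and, if it is not zero, every refraction index equal to one near the boundary. For the shape it is enough to know the eigenvalues up to rapidly decaying errors, and the result covers the classical Steklov problem. The statement on the refraction index holds on generic domains of every dimension. The proofs test a hypothetical isospectral partner against rapidly oscillating perturbations of the boundary.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Dirichlet-to-Neumann map}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary $\Sigma$ and outward unit normal $\nu$. We call $(\lambda,\tau)$ \emph{admissible} for $\Omega$ if $\lambda\in\R$, the function $\tau\in C^\infty(\overline\Omega;\R)$ equals $1$ near $\Sigma$, and the Dirichlet problem for $\Delta+\lambda\tau$ is uniquely solvable. The Dirichlet-to-Neumann map $\Lambda=\DN_\lambda(\Omega;\tau)$ sends the boundary values of a solution to its normal derivative. Its eigenvalues
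\[
\sigma_0(\Omega;\tau;\lambda)\le\sigma_1(\Omega;\tau;\lambda)\le\dots\nearrow\infty
\]
are those of the parametric Steklov problem
\[
\begin{cases}(\Delta+\lambda\tau)u=0&\text{in }\Omega;\\ \del_\nu u=\sigma u&\text{on }\Sigma.\end{cases}
\]

In scattering theory $\tau$ is a refraction index, $\sqrt\lambda$ is the frequency, and the $\sigma_j$ can be read from far-field measurements \cite{CCMM}. Lagac\'e and St-Amant \cite{LS} ask how much of $\Omega$, $\lambda$ and $\tau$ these numbers contain. On surfaces they find the full eigenvalue asymptotics. For $\tau\equiv1$ and $\lambda\neq0$ they extract from it $\lambda$, and the length and total geodesic curvature of each boundary component. We show that in dimension three, generically, all of the data can be recovered.

\subsection{Spectral determination}

For a closed $(n-1)$-manifold $M$, let $\CE(M)$ be the Baire space of smooth embeddings $M\to\R^n$ with the $C^\infty$ topology. We use the same letter for an embedding and its image. As in \cite{LS}, we write $a_j\sim b_j$ when $a_j-b_j=O(j^{-N})$ for every $N$.

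\begin{defi}
A closed Riemannian surface has \emph{simple length spectrum} if its unoriented closed geodesics, iterates included, are nondegenerate and have pairwise distinct lengths.
\end{defi}

\begin{thm}\label{thm:main}
Let $n=3$ and let $M$ be a closed connected orientable surface. There is a residual set $\CG\subset\CE(M)$ with the following property. Let $\Omega$ be bounded by a surface in $\CG$, and let $\Omega'\subset\R^3$ be any smooth bounded domain whose boundary has simple length spectrum. Let $(\lambda,\tau)$ and $(\lambda',\tau')$ be admissible for $\Omega$ and $\Omega'$.
\begin{enumerate}
\item[(A)] If
\begin{equation}\label{eq:iso}
\sigma_j(\Omega;\tau;\lambda)\sim\sigma_j(\Omega';\tau';\lambda'),
\end{equation}
then $\lambda'=\lambda$ and $\Omega'=R\Omega$ for an isometry $R$ of $\R^3$.
\item[(B)] If moreover the two sides of \eqref{eq:iso} are equal for all large $j$ and $\lambda\ne0$, then $\tau=\tau'\circ R$.
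\end{enumerate}
\end{thm}

Simplicity of the length spectrum is itself a generic property. Taking $\lambda=\lambda'=0$, we see that the Steklov spectrum is a complete invariant of congruence on a residual set of smooth domains in $\R^3$ with connected boundary. No symmetry, convexity or analyticity is assumed, and $\Omega'$ need not be close to $\Omega$. Statement (B) comes from a result valid in every dimension.

\begin{thm}\label{thm:index}
Let $n\ge2$ and let $M$ be connected. For every $\Omega$ whose boundary lies in a residual subset of $\CE(M)$ the following holds. If $(\lambda,\tau)$ and $(\lambda',\tau')$ are admissible and $\sigma_j(\Omega;\tau;\lambda)=\sigma_j(\Omega;\tau';\lambda')$ for all large $j$, then $\lambda\tau=\lambda'\tau'$ in $\Omega$.
\end{thm}

Only the domain is generic here: one domain serves for all frequencies and all indices.

\begin{rem}
Theorem \ref{thm:index} fails on any domain with a symmetry. It also fails if equality is weakened to $\sim$, because an interior change of $\tau$ alters $\Lambda$ by a smoothing operator. Statement (A) has no planar analogue, since for $\lambda=0$ the asymptotics see only the lengths of the boundary components \cite{GPPS}. Our proof of (A) does not remove the hypothesis on the length spectrum of $\del\Omega'$, and it does not cover $n\ge4$.
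\end{rem}

\subsection{Inverse spectral geometry}

Earlier uniqueness theorems for the Steklov spectrum of smooth Euclidean domains concern very symmetric ones. Polterovich and Sher \cite{PS} treated the ball in $\R^3$, Speciel \cite{Spe} balls of all dimensions, and Jin and Wang \cite{JW} concentric annuli. Wang and Yun \cite{WY} used noncommutative residues, as we do, to characterise balls in three-dimensional space forms. In the other direction, Hu, Shi and Tang \cite{HST} constructed noncongruent isospectral convex plane domains.

For coefficients, uniqueness is known when variables separate \cite{DKN}. The closest work to ours is that of Florentin \cite{Flo}. He uses the wave trace and the subprincipal symbol of $\Lambda$ to recover the boundary jet of a conformal factor, and obtains the same conclusion for potentials, when the boundary metric is given and is Anosov with simple length spectrum. To our knowledge, no published result recovers a general index in the interior from Steklov eigenvalues.

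For the Laplacian, our statement can be compared with Wolpert's theorem on generic hyperbolic surfaces \cite{Wol}, with Zelditch's on analytic plane domains with a symmetry \cite{Zel2}, and with the local rigidity in negative curvature proved in \cite{DDMO}.

\subsection{Sketch of the proof}

Suppose that a non-meagre set of surfaces $\Sigma$ have isospectral partners $\Sigma'$. A category argument then lets us add to $\Sigma$ a small perturbation of high frequency $\mu$, while the partner stays in a prescribed neighbourhood. The residues of the powers of $\Lambda$ force $\Sigma'$ to carry the same amount of curvature as $\Sigma$ at frequency $\mu$, in the $L^2$ sense. This refines the way Sobolev norms are controlled in the compactness theorem of Osgood, Phillips and Sarnak \cite{OPS}.

The wave invariants of a closed geodesic depend linearly on this curvature, to leading order. We choose the perturbation that changes them most for a given $L^2$ norm. The partner must produce the same change with the same norm, and the Cauchy--Schwarz inequality turns this into an inequality between geometric quantities of the two surfaces. Equality of lengths makes it an identity, which we differentiate and feed into the same argument. After three rounds, each closed geodesic is known as a space curve. These curves are generically dense in $\Sigma$, and we show that one isometry moves all of them onto $\Sigma'$.

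For the index we use relative traces of polynomials in $\Lambda$, which are analogues of Edward's zeta invariants \cite{Ed}. Their response to an oscillation of the boundary shows that the difference of the two Dirichlet-to-Neumann maps has a kernel that is flat on the diagonal. Unique continuation then reduces the question to Calder\'on's problem.

\subsection{Plan of the paper}

Section \ref{sec:generic} collects the genericity statements and Section \ref{sec:inv} the spectral invariants. Section \ref{sec:comp} contains the comparison principle. We recover the shape in Section \ref{sec:shape}, and the frequency and the index in Section \ref{sec:index}.

\subsection{Notation}

We write $A=\nabla\nu$ for the second fundamental form and $H=\tr A$. For $n=3$ we put $K=\det A$ and $\cof A=H\,\mathrm{Id}-A$. The geodesic with initial unit vector $v$ is $\gamma_v$. Along a geodesic, a dot is the derivative in arc length $s$, $(\bt,\bn)$ is an orthonormal frame of $\Sigma$ with $\bt=\dot\gamma$, and $\kappa=A(\bt,\bt)$. Primes refer to $\Sigma'$. A function is \emph{flat} at a point if its Taylor series vanishes there. The \emph{graph} of $V\in C^\infty(\Sigma)$ is $\{p+V(p)\nu(p)\}$.

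We use two standard consequences of interpolation inequalities (see \cite[\S12]{Ham}). Let $j\ge3$ and $0\le a_i\le j-1$. Given bounds on $\area(\Sigma)$ and $\norm A_{C^1}$,
\begin{align}
\int_\Sigma\prod_i|\nabla^{a_i}A|&\le C\big(1+\norm A_{H^{j-1}}^2\big)&&\text{if }\textstyle\sum a_i\le2j-2,\label{eq:int2}\\
\prod_i\norm A_{C^{a_i}}&\le C\big(1+\norm A_{C^{j-1}}\big)&&\text{if }\textstyle\sum a_i\le j.\label{eq:intsup}
\end{align}

\section{Generic boundaries}\label{sec:generic}

\subsection{A category lemma}

\begin{lem}\label{lem:cat}
Let $Y$ be a second countable space, let $Z_0\subset\CE(M)\times Y$, and let $\pi$ be the projection to $\CE(M)$. There is a subset $Z\subset Z_0$ such that
\begin{enumerate}
\item $\pi(Z_0\setminus Z)$ is meagre;
\item for each nonempty relatively open $W\subset Z$ there are $\Sigma_1\in\pi(W)$ and $N\in\N$ such that $\pi(W)$ is $C^\infty$-dense in a $C^N$-neighbourhood of $\Sigma_1$.
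\end{enumerate}
\end{lem}

\begin{proof}
Remove from $Z_0$ all relatively open sets with meagre projection. Countably many of them have the same union, which gives (1). If $O$ is open and $\pi(Z\cap O)$ is meagre, then so is $\pi(Z_0\cap O)$, and hence $Z\cap O=\emptyset$. So $\pi(W)$ is not meagre, and is dense in some nonempty open set.
\end{proof}

We call $Z$ the \emph{essential part} of $Z_0$. We use (2) in the following way, noting that $N$ can be increased at will. Let $V_\mu\in C^\infty(\Sigma_1)$, $\mu\in\N$, tend to $0$ in $C^N$. After a change of $V_\mu$ that is $O(\mu^{-\infty})$ in $C^\infty$, its graph is the image of an element of $\pi(W)$ for all large $\mu$.

\subsection{Generic surfaces in $\R^3$}

\begin{prop}\label{prop:generic}
Let $n=3$. The surfaces with the following properties form a residual set $\CG_0\subset\CE(M)$.
\begin{enumerate}
\item[(G1)] The length spectrum is simple.
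\item[(G2)] The union of the closed geodesics is dense.
\item[(G3)] For distinct unit tangent vectors $v,w$, the Taylor series of $K\circ\gamma_v$ and $K\circ\gamma_w$ at $0$ are distinct.
\item[(G4)] If $X$ is a Killing field of $\R^3$ and $X(\gamma_v(0))\ne0$, then $\ip{X,\nu}\circ\gamma_v$ is not flat at $0$.
\end{enumerate}
\end{prop}

\begin{proof}
(G1) For a residual set of embeddings all closed geodesics are nondegenerate \cite{St,ST}, so that only finitely many have length at most $T$. The first variation of length is $\int V\kappa\de s$, and $\kappa\not\equiv0$ on a closed curve. Taking $V$ supported near points that are not crossings, we can vary these primitive lengths independently. Hence (G1) up to length $T$ holds on an open dense set.

(G2) We adapt the argument of Irie \cite{Irie}, in the form given in \cite{IMN}. The widths $\omega_k$ of a closed surface depend continuously on the metric and satisfy $\omega_k^2/k\to c\area(\Sigma)$ for a universal $c>0$ \cite{IMN,LMN}. Each is a finite sum of lengths of closed geodesics \cite{CM}. Fix a nonempty open $U\subset M$ and a surface with (G1). Suppose that no graph of a small $V\in C_c^\infty(U)$ has a closed geodesic meeting $U$. These graphs then all have the same closed geodesics, so each $\omega_k$ takes countably many values and is constant. Thus the area is independent of $V$. This is false, because its second variation is $\int(|\nabla V|^2+O(V^2))$.

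So a dense set of surfaces have a primitive closed geodesic $\gamma$ meeting $U$. In Fermi coordinates $(s,y)$ near a simple point of $\gamma$ where $\kappa\ne0$, take $V=\eps f(s,y)y^2$ with a bump function $f\ge0$. Then $\gamma$ remains a geodesic and $K$ changes along it by $-2\eps\kappa f$. The periodic eigenvalues of $-\del_s^2-K$ move strictly monotonically, so $\gamma$ is nondegenerate for small $\eps\ne0$ and persists under further perturbations. Now let $U$ run through a countable base.

(G3), (G4) By parametric transversality, a system of more than $d$ equations in $d$ parameters has no solution for generic $\Sigma$, provided their differentials with respect to $\Sigma$ are independent. In particular $A$ generically vanishes nowhere. Let $v\neq w$, and let $v$ have base point $p$. Let the Taylor series of $V$ at $p$ start in degree $j+2\ge3$. For unit vectors $u$ at $p$, the derivatives of $K\circ\gamma_u$ at $0$ of order less than $j$ are unchanged, and the $j$th varies by $-\del_u^j\ip{\cof A(p),\nabla^2V}$. A nonzero operator with constant coefficients is surjective on polynomials. So for odd $j$ this variation can be made different for $v$ and $w$; if their base points differ, we take $V=0$ near that of $w$. The orders $j=1,3,\dots,13$ give a triangular system of seven independent equations in the six parameters $(v,w)$. This proves (G3).

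For (G4) we may restrict to those $X$ whose tangential part $X^T$ at $p$ is nonzero. If $V$ starts in degree $j+1\ge3$, the derivatives of $\ip{X,\nu}\circ\gamma_v$ of order less than $j$ are unchanged, and the $j$th varies by $-\del_v^j\del_{X^T}V$, which is arbitrary. The orders $j=2,\dots,10$ give nine independent equations in the eight parameters $(v,\R X)$.
\end{proof}

\section{Spectral invariants in dimension three}\label{sec:inv}

Until the end of Section \ref{sec:shape} we take $n=3$. The operator $\Lambda$ is a classical pseudodifferential operator whose symbol is computed from $\lambda$ and the jets of $A$ \cite{LU}. On a unit covector $\omega$, with unit orthogonal $\omega^\perp$, its principal symbol is $1$ and its subprincipal symbol is $-\frac12A(\omega^\perp,\omega^\perp)$ \cite[Ch.~12, App.~C]{Tay}. By Weyl's law, \eqref{eq:iso} implies $\area(\Sigma)=\area(\Sigma')$.

\subsection{Residues}

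Put $E_j=\int_\Sigma H(-\Delta_\Sigma)^jH$.

\begin{prop}\label{prop:energy}
There is $j_0\geq3$ such that, for $j\ge j_0$, \eqref{eq:iso} implies
\[
|E_j-E_j'|\le C_j\big(1+\norm A_{H^{j-1}}^2+\norm{A'}_{H^{j-1}}^2\big).
\]
Moreover $\norm{\nabla^jA}_{L^2}^2=E_j+O(1+\norm A_{H^{j-1}}^2)$. The constants depend only on $j$ and on bounds for $|\lambda|$, $|\lambda'|$, the areas and the $C^1$ norms of $A$ and $A'$.
\end{prop}

\begin{proof}
Let $k=2j$. The noncommutative residue $\res\Lambda^k$ is, up to normalisation, the residue at $z=-k$ of $\sum_{\sigma_i>0}\sigma_i^{-z}$ \cite{Wod}. It is therefore the same for both domains. It is the integral of a local invariant. By Weyl's invariant theory and scaling, this invariant is a universal combination of complete contractions of terms $\lambda^b\prod_i\nabla^{a_i}A$ with $2b+\sum(a_i+1)=2j+2$. The total number of indices is even, so $\sum a_i$ is even.

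Terms with one factor and $a_1>0$ are divergences. Terms with $\sum a_i\le2j-2$ satisfy \eqref{eq:int2} after integration by parts. The remaining terms are quadratic in $A$, with $b=0$. By the Codazzi, Gauss and Ricci identities, $\nabla^aA$ is totally symmetric modulo products containing $a-2$ derivatives. Integration by parts thus reduces each quadratic term to $\pm E_j$, up to the terms already estimated. This proves the second assertion, and also
\[
\res\Lambda^{2j}=c_jE_j+O\big(1+\norm A_{H^{j-1}}^2\big)
\]
with universal $c_j$. It remains to see that $c_j\ne0$ for large $j$.

As the formula is local, we test it with $\lambda=0$ on the periodic domain $\{x_3<\eps V\}$, where $V=2\cos x_1$. With $D=-i\nabla$ on $\R^2$, we have $\Lambda=|D|+\eps\Lambda_1+\eps^2\Lambda_2+\cdots$, where \cite{CS}
\begin{align*}
\Lambda_1&=D\cdot VD-|D|V|D|,\\
\Lambda_2&=|D|V|D|V|D|-\tfrac12\big(|D|^2V^2|D|+|D|V^2|D|^2+|\nabla V|^2|D|\big).
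\end{align*}
Since $\res$ is a trace, the coefficient of $\eps^2$ in $\res\Lambda^k$ is
\[
k\res\Big(|D|^{k-1}\Lambda_2+\tfrac12\sum_{a+b=k-2}|D|^a\Lambda_1|D|^b\Lambda_1\Big).
\]
Put $p=|\eta|$ and $q=|\eta+(1,0)|$. The matrix element of $\Lambda_1$ between these two frequencies is $\frac12((p-q)^2-1)$, and the shift by $(-1,0)$ contributes symmetrically. So $c_j$ is a positive multiple of the coefficient of $\log T$ in $\int_{|\eta|<T}\Phi\de\eta$ as $T\to\infty$, where
\[
\Phi=p^{k+1}(q-p)-\tfrac12p^k+\tfrac18\big(1-(p-q)^2\big)^2\sum_{a+b=k-2}p^aq^b.
\]
This coefficient does not change if the disc is replaced by the ellipse $p+q<T$. In elliptic coordinates $p+q=\cosh u$, $p-q=\cos v$, we have $\de\eta=pq\de u\de v$. The logarithm comes from the constant term of $pq\Phi$ as a Laurent polynomial in $e^u$. We find it by replacing $\cosh u$ with $\cos u$ and averaging. With $u=s-t$ and $v=s+t$, we must therefore average $pq\Phi$ over the torus, where
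\[
p=\cos s\cos t,\qquad q=\sin s\sin t,\qquad 1-(p-q)^2=\sin^2(s+t).
\]
Dropping the two terms that are odd in $s$, we are left with the mean of
\[
p^{k+2}q^2+\tfrac18\sin^4(s+t)\,pq\sum_{a+b=k-2}p^aq^b .
\]
The first term has mean at least $ck^{-3}$. Since $|p|+|q|\le1$, the second is exponentially small away from the finitely many points where $|p|=1$ or $|q|=1$. At distance $\delta$ from one of them it is $O(\delta^6e^{-ck\delta^2})$. Its mean is thus $O(k^{-4})$, and $c_j>0$ for large $j$.
\end{proof}

\subsection{Normal forms at a closed geodesic}

Let $\gamma$ be a primitive closed geodesic of length $L$ whose iterates are all nondegenerate. The Jacobi equation $\ddot Y+KY=0$ has Floquet solutions $Y_\pm$, and their multipliers $\zeta^{\pm1}$ are not roots of unity. In the hyperbolic case we take them real, with $Y_+$ growing and Wronskian $1$. In the elliptic case we take them conjugate, with Wronskian $i$. The function $\beta=Y_+Y_-$ is real and $L$-periodic, and
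\begin{equation}\label{eq:beta}
2\beta\ddot\beta-\dot\beta^2+4K\beta^2=\pm1,\qquad \dddot\beta=-4K\dot\beta-2\dot K\beta,
\end{equation}
with the plus sign in the elliptic case. In particular the zeros of $\beta$ are simple.

In Fermi coordinates the metric is $\mathsf j^2\de s^2+\de y^2$, where $\del_y^2\mathsf j=-K\mathsf j$. The nearby geodesics, parametrised by $s$, are the trajectories of the Hamiltonian $\mathsf h=-\mathsf j\sqrt{1-\eta^2}$. Let $\varsigma(s,y,\eta)$ be the subprincipal symbol multiplied by the speed $\mathsf j/\sqrt{1-\eta^2}$. Write $(y,\eta)=\sum_\pm a_\pm(Y_\pm,\dot Y_\pm)$ and $I=a_+a_-$. A formal periodic symplectic change of variables reduces the terms of $\mathsf h$ of degree at least three to the Birkhoff normal form $L^{-1}\sum_{m\ge2}b_mI^m$. In the new variables $\varsigma=L^{-1}\sum_{m\ge0}d_mI^m$, up to a derivative along the flow.

The next statement is the theorem of Guillemin \cite{Gui} and Zelditch \cite{Zel1}, in the generality given to it by Iantchenko, Sj\"ostrand and Zworski \cite{ISZ}. We recall how it is read from the trace formula.

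\begin{prop}\label{prop:bnf}
Assume \eqref{eq:iso}, and that $\Sigma$ and $\Sigma'$ have simple length spectrum. For each primitive closed geodesic $\gamma$ of $\Sigma$ there is a primitive closed geodesic $\gamma'$ of $\Sigma'$ with the same length and multipliers, and $b_m=b_m'$, $d_m=d_m'$ for all $m\ge2$.
\end{prop}

\begin{proof}
The two wave traces differ by a smooth function. The two orientations of a geodesic contribute equally, because $\Lambda$ equals its transpose. By \cite{DG}, the positive singularities are exactly the lengths of the closed geodesics, and their leading terms give $\{\zeta,\zeta^{-1}\}$. The primitive lengths are those that are not multiples of smaller ones.

If $\zeta<0$ we work with the doubled geodesic. By \cite{SZ,ISZ}, the singularity at $kL$ determines the expansion, as $h\to0$, of the trace of the $k$th power of the quantum monodromy operator. This operator has a normal form $\exp(-iF(\hat I;h)/h)$ with $F\sim F_0+hF_1+\cdots$. Here $F_0=-L+\alpha I+\sum b_mI^m$ generates the Poincar\'e map, and the transport equation gives $F_1=\sum d_mI^m$ up to a constant. The trace is the formal expansion in $h$ of
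\[
\sum_{l\ge0}\exp\Big(-\frac{ik}hF\big(\iota h(l+\tfrac12);h\big)\Big),
\]
with $\iota=1$ in the elliptic case, $\iota=-i$ in the hyperbolic case, and Abel summation in $l$. Label the multipliers so that $\zeta=e^{-i\iota\alpha}$. The leading coefficient has the form $\theta^k/(1-\zeta^k)$, and its values for $k\geq1$ determine $\theta$ and $\zeta$. At each further order, the new coefficients of $F$ enter through $k\theta^k\sum_l\Pi(l+\frac12)\zeta^{kl}$, where $\Pi$ is the polynomial they form. The sum is a rational function of $\zeta^k$, which takes infinitely many values, so $\Pi$ is determined.
\end{proof}

\begin{lem}\label{lem:top}
For $m\ge3$,
\begin{align*}
m!^2\,b_m&=\int_\gamma\beta^m\ip{\bn^{\otimes(2m-2)}\otimes\cof A,\nabla^{2m-2}A}\de s+O\big(1+\norm A_{C^{2m-3}}\big),\\
-2m!^2\,d_m&=\int_\gamma\beta^m\ip{\bn^{\otimes(2m+2)},\nabla^{2m}A}\de s+O\big(1+\norm A_{C^{2m-1}}\big).
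\end{align*}
The constants depend only on $m$ and on bounds for $L^{\pm1}$, $\norm A_{C^1}$, $\norm{Y_\pm}_{C^1[0,L]}$ and $|1-\zeta^l|^{-1}$, $1\le|l|\le2m$.
\end{lem}

\begin{proof}
Let $\mathsf h_d$ and $\varsigma_d$ be the parts of degree $d$ in $(y,\eta)$. Their coefficients are polynomials in the covariant derivatives of $A$. For $d\ge3$ we have $\mathsf h_d=\del_y^{d-2}K\,y^d/d!$, up to terms with at most $d-4$ derivatives in total. Similarly $\varsigma_d=-\frac12\nabla_\bn^dA(\bn,\bn)\,y^d/d!$, up to terms with at most $d-1$.

In the variables $a_\pm$ the quadratic part of $\mathsf h$ disappears. A monomial $a_+^ia_-^l$, or its part of mean zero if $i=l$, is removed by a Lie transform. Its generator is found by one integration in $s$, with the divisor $1-\zeta^{\pm(i-l)}$ if $i\neq l$. No coefficient is differentiated in this process. The resonant part of $y^{2m}$ is $\binom{2m}m\beta^mI^m$, so $\mathsf h_{2m}$ and $\varsigma_{2m}$ give the stated integrals, with errors covered by \eqref{eq:intsup}.

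Any other contribution to $b_m$ is a multilinear expression, bounded for the uniform norm, in at least two of the $\mathsf h_{d_i}$, with $d_i\ge3$ and $\sum(d_i-2)=2m-2$. Any other contribution to $d_m$ involves one $\varsigma_d$, $d\ge1$, and at least one $\mathsf h_{d_i}$, with $d+\sum(d_i-2)=2m$. We apply \eqref{eq:intsup} with $j=2m-2$ and $j=2m$ respectively.
\end{proof}

\section{A comparison principle}\label{sec:comp}

Fix $r\in\N$ and a closed surface $M'$, possibly disconnected. Let $Z_0$ be the set of pairs $z=(\Sigma,\Sigma')\in\CG_0\times\CE(M')$ such that $\Sigma'$ bounds a domain and has simple length spectrum, and such that \eqref{eq:iso} holds for some admissible data with $|\lambda|,|\lambda'|\le r$. Let $Z$ be its essential part. There are countably many choices of $r$ and $M'$. The congruence in Theorem \ref{thm:main} will therefore follow once we show that \emph{every pair in $Z$ is congruent}.

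Put $k_0=j_0+10$. Below, $W$ denotes a relatively open subset of $Z$ on which $\Sigma$ and $\Sigma'$ stay in small $C^{k_0}$-neighbourhoods of two fixed surfaces.

A \emph{support} over $W$ is a pair $S\subset\Sigma$, $S'\subset\Sigma'$ depending continuously on $z\in W$. Either both are primitive closed geodesics, or both are finite sets of constant cardinalities. We write $c\in\{1,2\}$ for their codimension and $\de s$ for arc length or counting measure. Let $US$ be the bundle of unit vectors in $T\Sigma$ normal to $S$, with its natural measure. It consists of two copies of the geodesic, or of finitely many circles.

\begin{defi}
A \emph{probe of order $j$} is a pair of tensor fields $P$, $P'$ of rank $j+2$ along $S$, $S'$, depending continuously on $z\in W$, such that
\begin{equation}\label{eq:probe}
\Big|\int_S\ip{P,\nabla^jA}\de s-\int_{S'}\ip{P',\nabla^jA'}\de s\Big|\le C(z)\big(1+\norm A_{C^{j-1}}+\norm{A'}_{C^{j-1}}\big).
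\end{equation}
We require that
\begin{itemize}
\item $S$ and $P$ depend only on $\Sigma$, in a Lipschitz way for the $C^{k_0}$ norm;
\item $P'$ is bounded in $C^1(S')$, uniformly on $W$;
\item $C(z)$ is bounded along any sequence in $W$ whose first components converge in $C^{k_0}$ to a point of $\pi(W)$.
\end{itemize}
The \emph{symbol} of the probe is the pair $(\hat P,\hat P')$, where $\hat P(s,\omega)=\ip{P(s),\omega^{\otimes(j+2)}}$ on $US$.

Let $u$, $u'$ be real functions on $US$, $US'$, depending on $z$. The pair $(u,u')$ is \emph{matched} if, for every $J$, it is a limit, uniformly in all variables, of linear combinations with constant coefficients of symbols of probes of order at least $J$.
\end{defi}

Matched pairs form a vector space. We will obtain them as follows. Suppose that $(ab^m,a'b'^m)$ is the symbol of a probe for all large $m$, with orders tending to infinity, and that $a,a',b,b'$ are bounded. By the Stone--Weierstrass theorem, $(a\varphi(b),a'\varphi(b'))$ is then matched for every continuous $\varphi$ with $\varphi(0)=0$.

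\begin{prop}\label{prop:comp}
If $(u,u')$ is matched, then $\norm u_{L^2(US)}\le\norm{u'}_{L^2(US')}$ at every $z\in W$. Wherever equality holds, we have $\ip{u,v}=\ip{u',v'}$ for all matched pairs $(v,v')$ with the same support.
\end{prop}

\begin{proof}
The second claim follows from the first, since a null vector of a nonnegative quadratic form lies in its kernel. Suppose that the first fails. Shrinking $W$, we may assume that
\begin{equation}\label{eq:contra}
\inf_W\norm u>\sup_W\norm{u'}.
\end{equation}

\textbf{Step 1:} We choose an extremal profile. Take $\Sigma_1$ and $N>k_0$ from Lemma \ref{lem:cat}, and an integer $a>N/2$. Without losing \eqref{eq:contra}, we replace $(u,u')$ by a finite sum $\sum_lc_l(\hat P_l,\hat P_l')$ of symbols of probes of orders $j_l\ge2a$. Identify the normal bundle of $S$ with $S\times\R^c$, with the measure $(2\pi)^{-c}\de s\de\xi$. Put $\omega=\xi/|\xi|$ and
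\[
\Psi(s,\xi)=\sum_lc_l(-1)^{\lfloor j_l/2\rfloor}(i|\xi|)^{j_l}\hat P_l(s,\omega),\qquad w(\rho)=\rho^{2a}\big(1+\ell(\rho^2-1)^2\big)^b,
\]
with an integer $b>\max j_l$. Define $\Psi'$ in the same way, and write $w$ for $w(|\xi|)$. We have $\Psi(s,-\xi)=\overline{\Psi(s,\xi)}$. On $US$, the real and imaginary parts of $\Psi$ are the even and odd parts of $u$, so $\norm\Psi_{L^2(US)}=\norm u$. As $\ell\to\infty$, the weight $w^{-2}$ concentrates on $|\xi|=1$, and
\[
\ell^{1/2}\norm{\Psi/w}^2\to C_b\norm u^2,\qquad\ell^{1/2}\norm{\Psi'/w}^2\to C_b\norm{u'}^2
\]
uniformly on $W$, with $C_b>0$. Fix $\ell$ so large that, on $\Sigma_1$,
\[
\norm{\Psi/w}>\Gamma:=\sup_W\norm{\Psi'/w}.
\]
For real $F\in C_c^\infty(S\times\R^c)$ put $f=-\Delta_yF$, and let $\hat f$ be its Fourier transform in $y\in\R^c$. The functions $w\hat f$ are dense among the $L^2$ functions with the same symmetry as $\Psi$. We can thus fix $F$ with
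\begin{equation}\label{eq:extremal}
\Big|\int\Psi\hat f\Big|>\Gamma\norm{w\hat f}.
\end{equation}

\textbf{Step 2:} We perturb $\Sigma_1$. In normal exponential coordinates around $S$, let
\[
V_\mu(s,y)=\mu^{-N-2+c/2}F(s,\mu y).
\]
Near a self-intersection of $S$ we add the contributions of the branches. Then $V_\mu\to0$ in $C^N$. After an $O(\mu^{-\infty})$ change, its graph $\Sigma_\mu$ is the first component of a pair $(\Sigma_\mu,\Sigma_\mu')\in W$. On $\Sigma_\mu$ define
\begin{align*}
\mathcal J_\mu&=\sum_lc_l(-1)^{\lfloor j_l/2\rfloor}\mu^{N-j_l-c/2}\int_S\ip{P_l,\nabla^{j_l}A_\mu}\de s,\\
\mathcal Q_\mu&=\mu^{2N}\big\lVert w\big(\sqrt{-\Delta}/\mu\big)H_\mu\big\rVert_{L^2}^2,
\end{align*}
and define $\mathcal J_\mu'$ and $\mathcal Q_\mu'$ on $\Sigma_\mu'$ likewise.

On a tube of area $O(\mu^{-c})$ we have
\[
\nabla^jA_\mu=\nabla^jA_1-\nabla^{j+2}V_\mu+O(\mu^{j-N-1+c/2}),
\]
and outside it the change is negligible. The set $S$ moves by $O(\norm{V_\mu}_{C^{k_0}})=o(1/\mu)$. Different branches of the tube overlap only along arcs of length $O(1/\mu)$. It follows that $\norm{A_\mu}_{H^j}\le C_j(1+\mu^{j-N})$ for all $j$, and that
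\begin{equation}\label{eq:limits}
\mathcal J_\mu\to\int\Psi\hat f,\qquad\mathcal Q_\mu\to\norm{w\hat f}^2.
\end{equation}

\textbf{Step 3:} We transfer this to the partner. The surfaces $\Sigma_\mu'$ are bounded in $C^{k_0}$. Proposition \ref{prop:energy} and induction on $j$ give
\begin{equation}\label{eq:Hj}
\norm{A_\mu'}_{H^j}\le C_j(1+\mu^{j-N})\quad\text{for all }j.
\end{equation}
The quantity $\mathcal Q_\mu$ is a fixed combination of the $\mu^{2N-2j}E_j$ with $j\ge2a>N$. So the same proposition gives $\mathcal Q_\mu'-\mathcal Q_\mu=O(\mu^{-2})$. By the Sobolev inequality $\norm T_\infty\le C(\mu\norm T_{L^2}+\mu^{-1}\norm{\nabla^2T}_{L^2})$, the $C^{j-1}$ norms of $A_\mu$ and $A_\mu'$ are $O(\mu^{j-N})$ for $j>N$. Hence \eqref{eq:probe} gives $\mathcal J_\mu'-\mathcal J_\mu=O(\mu^{-c/2})$. Thus $\mathcal J_\mu'$ and $\mathcal Q_\mu'$ also have the limits \eqref{eq:limits}.

\textbf{Step 4:} We find the profile of the partner. Along a subsequence, $\Sigma_\mu'$ converges in $C^{k_0-1}$, the sets $S'$ converge, and the $P_l'$ converge uniformly. As $W$ is small, the limit of $S'$ is a set of distinct points, or a primitive closed geodesic, which has finitely many self-intersections. For $j>N$ let
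\[
T^j_\mu(s,y)=\mu^{N-j-c/2}(\nabla^jA_\mu')\big(\exp_s(y/\mu)\big),\qquad(s,y)\in S'\times\R^c,
\]
written in a $C^1$-bounded orthonormal frame adapted to $S'$. By \eqref{eq:Hj}, these are bounded in $L^2$ on compact sets, with a bound independent of the set as $\mu\to\infty$. Up to errors tending to $0$ in $L^2_{\rm loc}$, the derivatives $\del_yT^j_\mu$ and $\mu^{-1}\del_sT^j_\mu$ are components of $T^{j+1}_\mu$. Passing to a further subsequence, we obtain weak limits $T^j\in L^2(S'\times\R^c)$ with
\[
\hat T^{j+1}=i\xi\otimes\hat T^j.
\]
Indeed, when $c=1$ the components with first index along $S'$ vanish, because $\mu^{-1}\del_sT^j_\mu\to0$ as distributions. The tensor $\nabla^jA'_\mu$ is totally symmetric up to an error whose $L^2$ norm is $O(1+\norm{A_\mu'}_{H^{j-1}})=o(\mu^{j-N})$, by \eqref{eq:int2}. So each $T^j$ is totally symmetric, and therefore
\[
\hat T^j=(i|\xi|)^j\omega^{\otimes(j+2)}g
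\]
for a single scalar function $g(s,\xi)$.

The $y$-derivatives of $T^j_\mu$ up to order two are bounded in $L^2_{\rm loc}$, so the restrictions to $y=0$ converge weakly in $L^2(S')$. Hence $\mathcal J_\mu'\to\int\Psi'g$, where $\Psi'$ now denotes the limit and satisfies $\norm{\Psi'/w}\le\Gamma$.

Finally, in the coordinates $(s,y)$ the function $\mu^{N-c/2}w(\sqrt{-\Delta}/\mu)H_\mu'$ is a fixed combination of contractions of the $T^j_\mu$. It converges weakly to the function with Fourier transform $wg$. On compact sets that avoid the fibres over self-intersections, the coordinates are injective for large $\mu$, with Jacobian $\mu^{-c}(1+o(1))$. Lower semicontinuity of the norm gives $\norm{wg}^2\le\lim\mathcal Q_\mu'$. Altogether,
\[
\Big|\int\Psi\hat f\Big|=\Big|\int\Psi'g\Big|\le\Gamma\norm{wg}\le\Gamma\norm{w\hat f},
\]
which contradicts \eqref{eq:extremal}.
\end{proof}

\section{Recovering the shape}\label{sec:shape}

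\subsection{Closed geodesics as space curves}

\begin{prop}\label{prop:curve}
Let $(\Sigma,\Sigma')\in Z$ and let $\gamma$ be a closed geodesic of $\Sigma$. There is an isometry $R$ of $\R^3$ such that $R\gamma\subset\Sigma'$ and $R\Sigma$ is tangent to $\Sigma'$ along $R\gamma$.
\end{prop}

\begin{proof}
We may take $\gamma$ primitive. Let $\gamma'$ be given by Proposition \ref{prop:bnf}. Both geodesics are nondegenerate, and each is the only one of its length. So they continue to a neighbourhood $W$ of the given pair, and the continuations still correspond. The pair in $Z$ is arbitrary, so the conclusion of each step below holds on all of $W$ and can be used to build probes in the next. Throughout, $\varphi$ is a continuous function with $\varphi(0)=0$, and we name a matched pair by its first member.

\textbf{Step 1:} We find the distribution of $\beta$. Take the support $(\gamma,\gamma')$. By Lemma \ref{lem:top}, the identities $d_m=d_m'$ and $b_m=b_m'$ give probes with symbols $\beta^m$ and $\kappa\beta^m$. The condition on $C(z)$ holds because the multipliers are common to both surfaces and are not roots of unity on $\pi(W)$. Thus $\varphi(\beta)$ and $\kappa\varphi(\beta)$ are matched.

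Proposition \ref{prop:comp} gives $\int\varphi(\beta)^2\de s\le\int\varphi(\beta')^2\de s$. As $\beta$ has finitely many zeros, this says that $\beta_*(\mathrm ds)\le\beta'_*(\mathrm ds)$. Both measures have mass $L$, so they are equal. The equality case of the proposition now applies to every $\varphi(\beta)$, and we obtain
\begin{equation}\label{eq:push}
\beta_*(\mathrm ds)=\beta_*'(\mathrm ds),\qquad\beta_*(\kappa\de s)=\beta_*'(\kappa'\de s).
\end{equation}

\textbf{Step 2:} We find the slopes of $\beta$. Call $t$ \emph{good} if it is a regular value of $\beta$ and $\beta'$ and is not attained at a self-intersection of either geodesic. The good values form an open dense set. Fix one, shrink $W$, and take the support
\[
S=\gamma(\beta^{-1}(t))=\{p_i\},\qquad S'=\gamma'(\beta'^{-1}(t))=\{p_i'\}.
\]
Put $e_i=\bt/\dot\beta$ at $p_i$. The densities in \eqref{eq:push} give, for all values near $t$,
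\begin{equation}\label{eq:dens}
\sum_i|e_i|=\sum_i|e_i'|,\qquad\sum_i\kappa(p_i)|e_i|=\sum_i\kappa'(p_i')|e_i'|.
\end{equation}
Apply $\del_t^j=(\dot\beta^{-1}\del_s)^j$ to the second identity. When all derivatives fall on $\kappa$ we get $|e_i|^{-1}\ip{e_i^{\otimes(j+2)},\nabla^jA}$. By \eqref{eq:beta}, every other term is a bounded multiple of a product containing at most $j-1$ derivatives of $A$. By \eqref{eq:intsup} we have a probe of order $j$. Hence the function equal to
\begin{equation}\label{eq:pointu}
|e_i|^{-1}\varphi(\ip{e_i,\omega})
\end{equation}
on the circle over $p_i$, for every $i$, is matched. Since $\varphi$ is arbitrary, Proposition \ref{prop:comp} gives
\[
\sum_{|e_i|>\rho}\frac{|e_i|^{-2}}{\sqrt{|e_i|^2-\rho^2}}\le\sum_{|e_i'|>\rho}\frac{|e_i'|^{-2}}{\sqrt{|e_i'|^2-\rho^2}}\qquad\text{for almost all }\rho>0.
\]
Letting $\rho\uparrow|e_i|$, we see that each $|e_i|$ occurs among the $|e_l'|$, with at least the same multiplicity. By the first identity in \eqref{eq:dens}, the two multisets coincide.

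\textbf{Step 3:} We find $\beta$ itself. By \eqref{eq:beta}, the Taylor series of $\beta$ at an oriented point of $\gamma$ determines that of $K$. By (G3), distinct oriented points have distinct series. In particular no series is constant. So the measure $\beta'_*(\mathrm ds)=\beta_*(\mathrm ds)$ has no atoms, and $\beta'$ is constant on no interval.

Consider an inverse branch $s'(t)$ of $\beta'$ on an interval of good values. By Step 2, $|\del_ts'|$ is at each $t$ equal to $|\del_ts_i|$ for one of the finitely many inverse branches $s_i$ of $\beta$. So locally on an open dense subset we have $s'=\pm s_i+\mathrm{const}$. Hence for a dense set of $s'$, and by compactness for all $s'$, there is an oriented point $\psi(s')$ of $\gamma$ at which $\beta$ has the same series as $\beta'$ has at $s'$. This point is unique, so $\psi$ is continuous, and its orientation is constant. We give $\gamma$ that orientation.

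Near any point some $\del_s^l\beta$ is a coordinate on $\gamma$, and $\del_s^l\beta'=(\del_s^l\beta)\circ\psi$. So $\psi$ is smooth, and comparing derivatives of order $l+1$ gives $\dot\psi=1$. After a translation, $\beta'=\beta$ and $K'=K$ as functions of $s$. This identification of $\gamma$ with $\gamma'$ is unique, and hence depends continuously on the pair in $W$.

\textbf{Step 4:} We find $A$ along $\gamma$. Return to the support of Step 2, labelled so that $p_i'$ corresponds to $p_i$. The pairs \eqref{eq:pointu} now have equal norms. Fix $i$, and write $\omega=\cos\theta\,\bt+\sin\theta\,\bn$ at $p_i$. The identity $\del_s^jK(p_i)=\del_s^jK'(p_i')$ gives a probe of order $j$. Its symbol vanishes over the other points, and over $p_i$ it is
\[
\cos^j\theta\,\cof A(\omega,\omega)=\cos^j\theta\,\big(A_{\bn\bn}\cos^2\theta-2A_{\bt\bn}\cos\theta\sin\theta+\kappa\sin^2\theta\big).
\]
These symbols are matched. We pair them with \eqref{eq:pointu} for $\varphi(\rho)=\rho^2$. By the equality case of Proposition \ref{prop:comp}, the integral
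\[
\int_0^{2\pi}\cos^{j+2}\theta\,\big(A_{\bn\bn}\cos^2\theta+\kappa\sin^2\theta\big)\de\theta
\]
is the same on both surfaces for all large $j$. Two even values of $j$ give $\kappa=\kappa'$ and $A_{\bn\bn}=A'_{\bn\bn}$ at $p_i$, and by density along all of $\gamma$. Since $K=K'$, the squares of $A_{\bt\bn}$ and $A'_{\bt\bn}$ also agree.

The frame along $\gamma$ satisfies
\begin{equation}\label{eq:darboux}
\dot\bt=-\kappa\nu,\qquad\dot\bn=-A_{\bt\bn}\nu,\qquad\dot\nu=\kappa\bt+A_{\bt\bn}\bn.
\end{equation}
If $A_{\bt\bn}$ were flat at $s$, the constant field $X=\bn(s)$ would violate (G4). So its zeros have finite order, and $A'_{\bt\bn}=\pm A_{\bt\bn}$ with one sign along the whole geodesic. We choose $\bn'$ so that the sign is $+$. The two frames then solve the same system \eqref{eq:darboux}, and $R$ is the isometry that matches them at $s=0$.
\end{proof}

\subsection{From the geodesics to the surface}

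So far the isometry depends on the geodesic. We remove this dependence using the following consequence of genericity.

\begin{lem}\label{lem:killing}
Let $\Sigma\in\CG_0$ and let $X\ne0$ be a Killing field of $\R^3$. Then $\ip{X,\nu}$ vanishes identically on no geodesic arc, and is flat at no point of $\Sigma$.
\end{lem}

\begin{proof}
If it vanishes on an arc, then $X=0$ there by (G4), so the arc is straight. The translation along the arc then violates (G4). If it is flat at $p$, then $X(p)=0$ by (G4), and the rotations generated by $X$ preserve the infinite jet of $\Sigma$ at $p$. This contradicts (G3).
\end{proof}

\begin{prop}\label{prop:congruent}
Every pair $(\Sigma,\Sigma')\in Z$ is congruent.
\end{prop}

\begin{proof}
Let $f\in C^\infty(\R^3)$ vanish exactly on $\Sigma'$, with $\nabla f\ne0$ there. For an isometry $R$ put $u_R=f\circ R|_\Sigma$. When $R_i\to R$ we write $R_i=R\exp(\eps_iX_i)$ with $\eps_i\ge0$ and $|X_i|=1$, and pass to a subsequence with $X_i\to X$. Then
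\begin{equation}\label{eq:uR}
u_{R_i}=u_R+\eps_iX(f\circ R)+o(\eps_i)\quad\text{in }C^\infty(\Sigma).
\end{equation}
Here $X(f\circ R)=\mathrm du_R(X^T)+\del_\nu(f\circ R)\ip{X,\nu}$. The factor $\del_\nu(f\circ R)$ is nonzero wherever $u_R$ and $\mathrm du_R$ vanish.

\textbf{Step 1:} We show that for each $p\in\Sigma$ some $u_R$ is flat at $p$. Let $\mathcal T$ be the set of $(v,R)$ such that $u_R$ and $\mathrm du_R$ vanish along all of $\gamma_v$. It is compact. By Proposition \ref{prop:curve} and (G2), it projects onto $\Sigma$.

Let $(v,R)\in\mathcal T$, with $u_R$ not flat at the base point of $v$. Let $k\ge2$ be the least order of vanishing of $u_R$ on $\gamma_v$. In Fermi coordinates along some compact arc, $u_R=y^kw$ with $w\ne0$. Suppose that $(v_i,R_i)\to(v,R)$ in $\mathcal T$. Then $\gamma_{v_i}$ contains a graph $y=y_i(s)$ over this arc, with $y_i\to0$. On it $\del_yu_{R_i}=0$, so $|y_i|^{k-1}=O(\eps_i)$, and hence $u_R=o(\eps_i)$. If $\eps_i\ne0$ infinitely often, \eqref{eq:uR} gives $\ip{X,\nu}=0$ on the arc, contrary to Lemma \ref{lem:killing}. So for large $i$ we have $\eps_i=0$ and $y_i=0$, which means that $v_i$ is tangent to $\gamma_v$.

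By second countability, all such pairs $(v,R)$ lie over countably many geodesics, whose union has measure zero. The compact set
\[
\mathcal F=\{(p,R):u_R\text{ is flat at }p\}
\]
therefore projects onto $\Sigma$.

\textbf{Step 2:} We show that $R$ is constant. The map $(p,R)\mapsto Rp\in\Sigma'$ is injective on $\mathcal F$. Indeed, if $R_1p_1=R_2p_2$, then $R_2^{-1}R_1$ takes the infinite jet of $\Sigma$ at $p_1$ to that at $p_2$. By (G3) it fixes $p_1$ and every tangent vector there. It cannot be the reflection in the tangent plane, since $K$ would then be flat at $p_1$. So it is the identity. Thus $p$ and $R$ are continuous functions of $p'=Rp$ on a compact set $C\subset\Sigma'$.

If $(p_i,R_i)\to(p,R)$ in $\mathcal F$, then $\eps_i=o(|p_i-p|)$. Otherwise $\eps_i\neq0$ and $|p_i-p|=O(\eps_i)$ along a subsequence. All derivatives of $u_R$ at $p_i$ are then $o(\eps_i)$, and \eqref{eq:uR} shows that $\ip{X,\nu}$ is flat at $p$, contrary to Lemma \ref{lem:killing}. Consequently
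\[
|p_i-p|=(1+o(1))|p_i'-p'|,\qquad\eps_i=o(|p_i'-p'|).
\]
The first relation implies that the surjection $C\to\Sigma$ does not increase two-dimensional Hausdorff measure. Since $\area(\Sigma)=\area(\Sigma')$ and $C$ is closed, we get $C=\Sigma'$. The second relation now says that $R$ has zero derivative on $\Sigma'$. Each component of $\Sigma'$ is thus contained in, and hence equal to, a congruent copy of $\Sigma$. Equality of the areas leaves only one component.
\end{proof}

\section{Recovering the frequency and the refraction index}\label{sec:index}

We return to an arbitrary dimension $n\ge2$.

\begin{lem}\label{lem:lambda}
If $\sigma_j(\Omega;\tau;\lambda)\sim\sigma_j(\Omega;\tau';\lambda')$, then $\lambda=\lambda'$.
\end{lem}

\begin{proof}
Suppose that $\lambda>\lambda'$. The factorisation in \cite{LU,LS} shows that $\Lambda'-\Lambda$ has order $-1$ and principal symbol $(\lambda-\lambda')/(2|\xi|)$. Hence
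\[
\Lambda'\ge\Lambda+\tfrac12(\lambda-\lambda')(\Lambda+C)^{-1}-C_1(\Lambda+C)^{-2}
\]
for large constants $C$ and $C_1$. The min-max principle gives $\sigma_j'-\sigma_j\ge c/\sigma_j$ for large $j$. By Weyl's law, this is not $O(j^{-\infty})$.
\end{proof}

Fix $r\in\N$. We now let $Z_0$ be the set of triples $(\Sigma,q_0,q_1)\in\CE(M)\times C^\infty(\R^n;\R)^2$ such that
\begin{itemize}
\item $q_0$ and $q_1$ equal a common constant $\lambda$ outside $\Omega$ and within distance $1/r$ of $\Sigma$;
\item the Dirichlet-to-Neumann maps $\Lambda_i$ of $\Delta+q_i$ are defined;
\item their $j$th eigenvalues coincide for $j\ge r$, and lie in $[-r,r]$ for $j<r$.
\end{itemize}
Let $Z$ be its essential part. Denote by $P_i(w,x)$, $w\in\Omega$, $x\in\Sigma$, the Poisson kernels. By Green's formula, $B=\Lambda_1-\Lambda_0$ has the smooth symmetric kernel
\begin{equation}\label{eq:B}
B(x,y)=\int_\Omega(q_0-q_1)(w)P_1(w,x)P_0(w,y)\de w.
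\end{equation}

\begin{prop}\label{prop:flat}
For every triple in $Z$, the kernel $B$ vanishes to infinite order on the diagonal.
\end{prop}

\begin{proof}
Suppose that this fails for some triple, and let $m$ be the least order of vanishing on the diagonal. It is even because $B$ is symmetric.

\textbf{Step 1:} We choose a test functional. Let $\phi$ be the distance in $\Sigma$ from a point, and let $a$ be a real bump function supported where $\phi$ is smooth. For $b$ supported in the support of $a$, the symbolic calculus gives
\begin{equation}\label{eq:wkb}
\Lambda_i(e^{i\mu\phi}b)=e^{i\mu\phi}\big(\mu b+\mathcal Lb+O(\mu^{-1})\big),\qquad\mathcal L=-i\nabla\phi\cdot\nabla+c_\phi,
\end{equation}
where the function $c_\phi$ depends only on $\Sigma$ and $\phi$. Put
\[
\mathcal I=\operatorname{Re}\int_\Sigma a(x)\,\mathcal L_y^m\big(a(y)B(x,y)\big)\big|_{y=x}\de x.
\]
For the given triple, the integrand is $\pm a^2$ times the $m$th derivative of $B(x,\cdot)$ at $x$ in the direction $\nabla\phi$. So we can choose $\phi$ and $a$ with $\mathcal I\ne0$.

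The number $\mathcal I$ depends continuously on the hypersurface and the potentials. Let $W$ be a small neighbourhood of the triple in $Z$. Then, for some $\delta>0$, the following holds whenever a hypersurface from $W$ is combined with a pair of potentials from $W$. The potentials are uniformly bounded and are constant on a fixed collar, the Dirichlet problems are uniformly solvable, and $|\mathcal I|\ge\delta$.

Take $\Sigma_1$ and $N>m+11$ from Lemma \ref{lem:cat}, and fix $k>N+m+10$. There are functions $V=2a\cos\mu\phi+O(\mu^{-\infty})$ on $\Sigma_1$, and potentials $q_0,q_1$ depending on $\mu$, such that the graph of $\mu^{-N}V$ and these potentials form a triple in $W$. On $\Sigma_1$ itself, elliptic regularity in the collar shows that the $\Lambda_i$ stay in a bounded set of operators of order one. It also shows that the $P_i=P_i(w,\cdot)$, for $w$ in the support of $q_0-q_1$, stay bounded in $C^\infty$. All estimates below are uniform in $w$ and in the potentials.

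\textbf{Step 2:} We write a trace identity. Put $\Lambda_s=\Lambda_0+sB$. For a polynomial $f$ with primitive $F$,
\[
\int_0^1\tr\big(Bf(\Lambda_s)\big)\de s=\sum_{j<r}\big(F(\sigma_j(\Lambda_1))-F(\sigma_j(\Lambda_0))\big)
\]
on $Z_0$. To see this, differentiate $\tr(F(\Lambda_s)e^{-t\Lambda_s})$ in $s$ and let $t\downarrow0$, using that $B$ is smoothing. We take $f(\sigma)=\sigma^{2k}(\sigma-\mu)^m$.

Identify the graph of $\eps V$ with $\Sigma_1$, and let $J$ be its area element. With all factors computed on that graph, set
\begin{equation}\label{eq:Q}
Q(\eps)=\int_{\Sigma_1}(JP_1)\,\Lambda_s^k(\Lambda_s-\mu)^m\Lambda_s^k\,P_0.
\end{equation}
By \eqref{eq:B}, the trace identity reads
\begin{equation}\label{eq:trace}
\int_0^1\!\!\int(q_0-q_1)\,Q(\mu^{-N})\de w\de s=O(\mu^m).
\end{equation}

\textbf{Step 3:} We bound the Taylor remainder of $Q$. Pull the Dirichlet problems back to the domain bounded by $\Sigma_1$, using $\mathrm{Id}+\eps\tilde V$, where $\tilde V$ extends $V\nu$ along the normals with a fixed cutoff in the collar. In divergence form, the coefficients are holomorphic in $\eps$. For complex $|\eps|\le\mu^{-4}$ they change by $O(\mu^{\alpha-3})$ in $C^\alpha$. A Neumann series in $C^{3/2}$ shows that the factors in \eqref{eq:Q} are holomorphic on this disc. Schauder estimates in the collar and the product rule in H\"older spaces give
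\[
\norm{P_i}_{C^\alpha}\le C_\alpha\mu^\alpha,\qquad\norm{\Lambda_su}_{C^\alpha}\le C_\alpha\big(\norm u_{C^{\alpha+1}}+\mu^{\alpha-3}\norm u_{C^{3/2}}\big)
\]
for $\alpha=\frac12,\frac32,\dots$. So if $\norm u_{C^\alpha}=O(\mu^{\alpha+l})$ for all these $\alpha$, then $\Lambda_su$ satisfies the same bounds with $l+1$ in place of $l$. Hence $Q=O(\mu^{2k+m+1})$ on the disc. By Cauchy's estimates, at $\eps=\mu^{-N}$,
\begin{equation}\label{eq:taylor}
Q(\eps)=Q_0+\eps Q_1+\eps^2Q_2+O(\eps^3\mu^{2k+m+13}).
\end{equation}
By the choice of $N$, the error is $o(\eps^2\mu^{2k+2})$.

\textbf{Step 4:} We compute the coefficients. Consider first the terms in which at most one factor of \eqref{eq:Q} is differentiated in $\eps$. The other factors can be applied to the smooth functions $P_0$ and $P_1$, so these terms are $O(\mu^{m+10})$ by Cauchy's estimates for the one factor. This covers $Q_0$, $Q_1$ and part of $Q_2$.

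In the remaining terms of $Q_2$, two different factors are differentiated once. Hadamard's variational formulas at $\eps=0$ are
\begin{gather*}
\del_\eps J=HV,\qquad\del_\eps P_i=-\Lambda_i(VP_i)-HVP_i,\\
(\del_\eps\Lambda_i)u=-\operatorname{div}(V\nabla u)-\Lambda_i(V\Lambda_iu)-HV\Lambda_iu-\lambda Vu.
\end{gather*}
Say that a function has \emph{order $l$} if it equals $2\mu^l\operatorname{Re}(e^{i\mu\phi}b_\mu)+O(\mu^{-\infty})$, with $b_\mu$ bounded in $C^\infty$ and supported in the support of $a$. The variations of $P_0$ and $JP_1$ have order $1$, with $b_\mu=-aP_i+O(\mu^{-1})$. The operator $\del_\eps\Lambda_s$ and its transpose take bounded families of smooth functions to functions of order $1$. By \eqref{eq:wkb}, $\Lambda_s$ raises the order by one, while $\Lambda_s-\mu$ preserves it.

Each of these terms is therefore the pairing of two functions of order $1$, through the factors lying between the two differentiated ones. If some factor $\Lambda_s-\mu$ is not between them, the term is $O(\mu^{k+m+2})$. Otherwise it is $O(\mu^{l+2})$, where $l$ is the number of factors $\Lambda_s$ between them. We have $l=2k$ only when the two end factors are differentiated. Products that oscillate like $e^{\pm2i\mu\phi}$ have negligible integrals. So
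\[
Q_2=2\mu^{2k+2}\operatorname{Re}\int_{\Sigma_1}aP_1\,\mathcal L^m(aP_0)+O(\mu^{2k+1}).
\]
We insert this and \eqref{eq:taylor} in \eqref{eq:trace}, and use \eqref{eq:B}. The result is
\[
2\mu^{2k+2-2N}\big(\mathcal I+o(1)\big)=O(\mu^{m+10}).
\]
Since $|\mathcal I|\ge\delta$, this contradicts the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $\Sigma$ lie outside the meagre sets $\pi(Z_0\setminus Z)$ for all $r$. By Lemma \ref{lem:lambda}, $\lambda=\lambda'$. Put $q_0=\lambda\tau$ and $q_1=\lambda\tau'$, extended by $\lambda$. Then $(\Sigma,q_0,q_1)\in Z$ for some $r$.

Fix $x\in\Sigma$, and let $u=P_1(\cdot,x)-P_0(\cdot,x)$. This function is smooth on $\overline\Omega$, solves $(\Delta+\lambda)u=0$ in a collar of $\Sigma$, and has Cauchy data $(0,B(\cdot,x))$. By Proposition \ref{prop:flat} and the equation, $u$ is flat at $x$. Its odd reflection in boundary normal coordinates solves the Helmholtz equation for a Lipschitz metric. A solution of such an equation that vanishes to infinite order at a point of a connected open set is zero \cite{AKS}. So $u=0$ in the collar, and $B(\cdot,x)=0$. Thus $\Lambda_0=\Lambda_1$.

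The Dirichlet-to-Neumann map determines a smooth potential, by Sylvester and Uhlmann \cite{SU} for $n\ge3$ and by Bukhgeim \cite{Buk} for $n=2$. Hence $q_0=q_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Remove from $\CG_0$ the countably many meagre sets $\pi(Z_0\setminus Z)$ of Section \ref{sec:comp}, and intersect the result with the residual set of Theorem \ref{thm:index}. This defines $\CG$. If \eqref{eq:iso} holds, Proposition \ref{prop:congruent} gives $\Sigma'=R\Sigma$, and hence $\Omega'=R\Omega$. The pair $(\lambda',\tau'\circ R)$ is admissible for $\Omega$. Lemma \ref{lem:lambda} completes the proof of (A), and Theorem \ref{thm:index} gives (B).
\end{proof}

\end{document}
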